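\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{enumitem}
\setlist{leftmargin=2.6em,itemsep=0.2em,topsep=0.2em}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\EDF}{\textsc{EDF}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\free}{\operatorname{free}}
\newcommand{\late}{\operatorname{late}}
\newcommand{\cov}{\operatorname{cov}}

\title{Approximation Schemes for General Scheduling on a Single Machine}
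\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the general scheduling problem, each of $n$ jobs has a release date $r_j$, a
processing time $p_j$, and a nondecreasing cost function $f_j$. The jobs run
preemptively on one machine, and the goal is to minimize $\sum_j f_j(C_j)$.
Weighted flow time and weighted tardiness are special cases. It has been open
whether the problem admits an approximation scheme.

We give a deterministic $(1+\varepsilon)$-approximation algorithm with running
time $2^{(2^{1/\varepsilon}\log (nP))^{O(1)}}$, where $P=\max_j p_j$. This is a
quasi-polynomial-time approximation scheme for quasi-polynomially bounded
processing times. It improves the ratio $2+\varepsilon$ of Armbruster,
Rohwedder, and Wiese.

The algorithm rests on a block--island decomposition, loosely resembling the one that
Arancibia-Castillo and Soto found for $k$-sum lateness. We show that when two
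families of job windows cross, the deadlines of one family can be rounded. The
families that remain form an outerplanar graph, whose separators guide a
recursion.

We also prove that the problem is APX-hard when processing times are unbounded,
so it has no polynomial-time approximation scheme unless P\,=\,NP. Even for
instances whose numbers are $O(n)$, such a scheme would solve 3-SAT with $m$
clauses in time $2^{m^{2/3+o(1)}}$.
\end{abstract}

\section{Introduction}

Many single-machine problems have the following form. Jobs arrive over time, the
machine may interrupt a job and resume it later, and each job pays a cost that
grows with its completion time $C_j$. The cost $w_j(C_j-r_j)$ gives
\emph{weighted flow time}. A cost that is zero until a due date and linear
afterwards gives \emph{weighted tardiness}. A cost that jumps to infinity gives
a hard deadline.

Bansal and Pruhs~\cite{BP14} proposed to treat all these objectives together, by
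giving every job its own cost function. The model also covers mixed workloads,
in which some jobs have hard deadlines and others pay for waiting.

\paragraph{The optimization problem.}
An instance of the \emph{general scheduling problem} (GSP) has $n$ jobs. Job $j$
has an integral release date $r_j\ge0$, an integral processing time $p_j\ge1$,
and a nondecreasing cost function $f_j$ with values in
$\mathbb{Q}_{\ge0}\cup\{\infty\}$. We want a preemptive schedule $S$ on one
machine that attains
\[
\OPT=\min_S\sum_{j=1}^n f_j(C_j(S)).
\]
Let $P=\max_j p_j$. The best published ratios are $O(\log\log P)$ in polynomial
time~\cite{BP14} and $2+\varepsilon$ in time quasi-polynomial in $n$ and
$P$~\cite{ARW25}. The best published lower bound is strong NP-hardness
(see~\cite{AHMVW17}), and the existence of a polynomial-time approximation scheme
(PTAS) is stated as open in~\cite{ARW25}.

\paragraph{Why release dates make a difference.}
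A natural plan is to divide the time axis in the middle, round the completion
times of the jobs that cross the division to a few values, and recurse. Release
dates obstruct this plan. For $i=1,\dots,m$, release two unit jobs at time $i-1$
with hard deadline $2m-i+1$. The pairs $i,\dots,m$ fill the interval
$[i-1,2m-i+1]$ exactly, so one job of pair $i$ must finish at time $2m-i+1$.
Thus $m$ jobs cross the midpoint, each is the outcome of a separate choice, and
their completion times cannot be rounded. The algorithm of~\cite{ARW25} lets
both halves pay for certain crossing jobs, which is where it loses a factor of
two.

The windows in this example are nested. One can therefore separate a middle
interval from its complement while keeping both ends of every window on the same
side. We show that, up to a small loss, nested windows are the only ones that
resist rounding.

\paragraph{Our contributions.}
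We determine when GSP has an approximation scheme.
\begin{itemize}
\item \textbf{Complexity.} GSP is APX-hard, even for the objective of minimizing
the number of late jobs subject to hard deadlines. If all numbers are at most
$2n$, a PTAS would still solve 3-SAT with $m$ clauses in time
$2^{m^{2/3+o(1)}}$ (Theorem~\ref{thm:hardness}).

\item \textbf{Structure.} Some near-optimal solution has a recursive
block--island decomposition (Theorem~\ref{thm:block-island}). The recursion has
logarithmic depth, and each of its steps is described by polylogarithmically
many integers.

\item \textbf{Approximation scheme.} GSP has a $(1+\varepsilon)$-approximation
algorithm with running time $2^{(2^{1/\varepsilon}\log(nP))^{O(1)}}$
(Theorem~\ref{thm:qptas}). This is a quasi-polynomial-time approximation scheme
(QPTAS) when $P$ is quasi-polynomial in $n$, the assumption also made
in~\cite{ARW25}. By Theorem~\ref{thm:hardness}, the assumption cannot be dropped
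unless NP has quasi-polynomial-time algorithms. The scheme extends to the sum of
the $k$ largest job costs (Corollary~\ref{cor:topk}).
\end{itemize}

\paragraph{Organization.}
Section~\ref{sec:prelim} collects notation and basic facts. The rest of the paper
has two parts that do not depend on each other.
\begin{itemize}
\item \emph{Lower bounds:} Section~\ref{sec:hardness} reduces 3-SAT to GSP
through a covering problem on trees.
\item \emph{Upper bound:} Section~\ref{sec:rows} rewrites GSP as a covering
problem. Section~\ref{sec:structure} proves the decomposition and derives the
algorithm.
\end{itemize}

\paragraph{Related work.}
Approximation schemes are known for particular cost functions. Afrati et
al.~\cite{Afrati99} gave a PTAS for weighted completion time. For weighted flow
time, a sequence of constant-factor algorithms~\cite{BGK18,FKL19,RW21} led to the
PTAS of Armbruster, Rohwedder, and Wiese~\cite{ARW23}. The same authors gave a
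QPTAS for weighted tardiness with quasi-polynomial $P$~\cite{ARW25}. For
arbitrary costs and a common release date, Cheung, Mestre, Shmoys, and
Verschae~\cite{CMSV17} gave a polynomial-time $(4+\varepsilon)$-approximation. In
that setting, and for quasi-polynomially bounded data, H\"ohn, Mestre, and
Wiese~\cite{HMW14} obtained the ratio $e+\varepsilon$ in quasi-polynomial time,
and Antoniadis et al.~\cite{AHMVW17} obtained a QPTAS.

Also related is the work of Arancibia-Castillo and Soto~\cite{AS26} on
minimizing the sum of the $k$ largest lateness values. Building on
Woeginger~\cite{Woe91}, they shift due dates according to an optimal schedule and
sort the jobs again. They also prove that, in some optimal schedule, the
exceptional jobs of each class form a suffix of a fixed order, while the other
jobs matter only as blocks. Their algorithm can therefore guess counts in place
of sets. Our decomposition loosely resembles theirs and takes its name from it. We
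shift deadlines, guess a suffix of each class, and aggregate everything outside a
few islands into blocks. Their exchange lemmas do not apply here, so the
structural proofs are different.

Several ingredients are borrowed. The covering view of GSP is due to Bansal
and Pruhs~\cite{BP14}. The rows of Section~\ref{sec:rows} come
from~\cite{RW21,ARW25}. Replacing a set of jobs by a step function goes back
to~\cite{BCES06}. Paying for the resulting error with a few extra jobs that are
extreme in some order appears in~\cite{HMW14,AHMVW17,ARW25}, and our quotas play
the role of the artificial rays of~\cite{ARW25}. Adamaszek and
Wiese~\cite{AW13} obtained a QPTAS by guessing separators of an unknown solution.
Our main addition is Lemma~\ref{lem:shift}, which uses an actual schedule to show
that a cheap separator exists.

The lower bound is closest to work of Chakrabarty, Grant, and
K\"onemann~\cite{CGK10}, who proved that covering a tree by paths with priorities
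is APX-hard. We borrow the shape of their tree and the use of decreasing
priorities. The trade-off between the size and the length of a path is in the
spirit of the parameterized hardness proof for unsplittable flow
cover~\cite{CW20}.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Instance and schedules.}
Let $[m]=\{1,\dots,m\}$, and let $\one[\cdot]$ be the indicator of a condition.
We also call $p_j$ the \emph{size} of job $j$. A schedule gives each job $j$
exactly $p_j$ unit slots $[t,t+1]$ with integral $t\ge r_j$, and gives each slot
to at most one job. Nothing is gained by preempting at fractional times.

\paragraph{Input model.}
Cost functions are accessed through a value oracle. Running times count oracle
calls and arithmetic operations. In the lower bounds, the cost functions are
explicit step functions.

\paragraph{Deadlines and slack.}
A \emph{deadline vector} $d$ has integral entries $d_j\ge r_j$. It is
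\emph{feasible} if some schedule meets it, that is, has $C_j\le d_j$ for all $j$.
The \emph{earliest-deadline-first} (\EDF{}) schedule ranks the jobs by deadline,
with ties broken by index, and always runs the first released unfinished job in
this ranking. For integers $s\le t$, define
\[
J_d(s,t)=\{j: r_j\ge s,\ d_j\le t\},
\qquad
\sigma_d(s,t)=t-s-\sum_{j\in J_d(s,t)}p_j .
\]
We call $\sigma_d(s,t)$ the \emph{slack} of $[s,t]$.

\begin{lemma}[Horn~\cite{Horn74}]
\label{lem:horn}
A deadline vector $d$ is feasible if and only if $\sigma_d(s,t)\ge0$ for all
$s\le t$. It suffices to check the pairs in which $s$ is a release date and $t$
is a deadline. If $d$ is feasible, then \EDF{} meets it.
\end{lemma}

Slack can be read off any schedule $S$, whether or not $S$ meets $d$. Let
$\free(s,t)$ be the amount of time in $[s,t]$ that $S$ does not spend on
$J_d(s,t)$. Let $\late(s,t)$ be the work that $S$ does on $J_d(s,t)$ after time
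$t$. No job of $J_d(s,t)$ runs before $s$, so
\begin{equation}
\label{eq:free-late}
\sigma_d(s,t)=\free(s,t)-\late(s,t).
\end{equation}

\paragraph{Quantiles.}
We write $[y,z)$ for the set of integers $y,\dots,z-1$ and call $y$ and $z$ its
\emph{endpoints}. A \emph{cut} at $y$ separates $y-1$ from $y$.

\begin{lemma}
\label{lem:quantile}
Let the integers of an interval have nonnegative weights with sum $W$, and let
$M\ge1$ be an integer. With at most $2M$ cuts, the interval can be divided into
subintervals each of which is a singleton or has weight at most $W/M$.
\end{lemma}

\begin{proof}
Scan from left to right. Whenever the accumulated weight exceeds $W/M$, cut on
both sides of the current integer and reset the weight to zero. This happens
fewer than $M$ times.
\end{proof}

\section{APX-hardness of general scheduling}
\label{sec:hardness}

Call an instance of GSP a \emph{late-jobs instance} if every cost function is $0$
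up to a due date, $1$ from there up to a hard deadline, and $\infty$ afterwards.
The two dates may coincide. We prove the lower bounds for such instances. We first
embed a covering problem on trees in GSP, and then show that this covering problem
is hard.

\subsection{From tree cover to scheduling}

An instance of \emph{tree cover} is a rooted tree with an integral demand
$h(\nu)\ge0$ at each node $\nu$, together with a set of \emph{segments}. A
segment is a path from a node upward to one of its ancestors, and it has a
positive integral size. A \emph{cover} is a set of segments such that, for every
node $\nu$, the segments containing $\nu$ have total size at least $h(\nu)$. We
want a cover with as few segments as possible.

\begin{proposition}
\label{prop:tree-to-gsp}
A tree cover instance can be transformed in polynomial time into a late-jobs
instance with the same optimal value. All numbers of the new instance are
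$O(N\Theta)$, where $N$ is the number of nodes and $\Theta$ is one plus the sum
of all demands and sizes.
\end{proposition}

\begin{proof}
Add a new root with demand $0$. Traverse the tree depth first, starting at time
$0$, and let $\Theta$ time units pass between consecutive events, where an event
is entering or leaving a node. Let $I_\nu=[s_\nu,t_\nu]$ be the time from
entering $\nu$ to leaving it. Any two of these intervals are nested or disjoint,
and their endpoints are distinct multiples of $\Theta$.

Consider a segment with lowest node $\nu$, and let $\nu'$ be the parent of its
highest node. Create a job of the same size with release date $s_\nu$, due date
$t_\nu$, and hard deadline $t_{\nu'}$. We say that this job \emph{belongs} to
$\nu$. Let $\pi(\nu)$ be the total size of these jobs for $\nu$. For each node
$\nu$, also create a filler job belonging to $\nu$. It has release date $s_\nu$,
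due date and hard deadline $t_\nu$, and size
\[
|I_\nu|+h(\nu)-\pi(\nu)-\sum_{\nu''\text{ child of }\nu}\bigl(|I_{\nu''}|+h(\nu'')\bigr).
\]
This size is positive, because the children leave at least $\Theta$ units of
$I_\nu$ uncovered. The jobs belonging to the subtree of $\nu$ have total size
$|I_\nu|+h(\nu)$.

For a set $X$ of segments, let $d^X$ give the jobs of $X$ their hard deadlines
and all other jobs their due dates. It suffices to show that $d^X$ is feasible
exactly when $X$ is a cover.

The set $J_{d^X}(s_\nu,t_\nu)$ consists of the jobs belonging to the subtree of
$\nu$, except for the segments of $X$ that contain $\nu$. Hence the slack of
$I_\nu$ is nonnegative exactly when $X$ meets the demand of $\nu$.

Now let $s$ be a release date and $t>s$ a deadline, and suppose that $[s,t]$ is
not one of the intervals $I_\nu$. The maximal intervals $I_\nu$ inside $[s,t]$
leave at least $\Theta$ units of $[s,t]$ uncovered. Every job of $J_{d^X}(s,t)$
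belongs to the subtree of one of the corresponding nodes. These jobs therefore
have total size at most $t-s-\Theta+\sum_\nu h(\nu)<t-s$. The claim follows from
Lemma~\ref{lem:horn}.
\end{proof}

APX-hardness alone can be deduced from this proposition and~\cite{CGK10}, by
encoding priorities as widely separated sizes. The construction below also
controls the magnitude of the numbers, which we need for bounded instances.

\subsection{Hard instances of tree cover}

A \emph{comparison instance} has variables $x_u$ with values in $[q]$, and $L$
constraints of the form $\varphi(x_u)\ge\psi(x_v)$. Each constraint has its own
maps $\varphi,\psi:[q]\to[q]$. The instance has \emph{degree} $\Delta$ if every
variable has between $1$ and $\Delta$ occurrences.

\begin{lemma}
\label{lem:gap}
There are constants $\Delta\ge1$ and $\xi\in(0,1)$ with the following property.
A 3-CNF formula with $m$ clauses can be transformed, in time polynomial in $m$,
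$L$, and $q$, into a comparison instance of degree $\Delta$. If the formula is
satisfiable, so is the instance. Otherwise every assignment violates at least
$\xi L$ constraints. We may require either
\begin{enumerate}[label=(\roman*)]
\item $L\le m^{1+o(1)}$ and $q=O(1)$, or
\item $L\le m^{2/3+o(1)}$ and $\log q\le m^{2/3+o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Dinur's PCP theorem of near-linear size~\cite{Dinur07}, the formula can be
transformed in polynomial time into $N\le m(\log m)^{O(1)}$ constraints, each on
two variables over an alphabet of constant size. They are all satisfiable if the
formula is. Otherwise every assignment violates a constant fraction of them. Each
step below preserves satisfiability and changes this fraction by at most a
constant factor.

\emph{Grouping.} This step is used only for (ii). Let $\rho=\lceil N^{1/3}\rceil$.
Divide the variables into $\rho$ groups of size $O(N^{2/3})$, and regard each
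group as one variable. For each ordered pair of groups, divide the constraints
between them into batches of size $\rho$ and at most one smaller batch. Regard
each batch as one constraint. There are at most $N/\rho+\rho^2=O(N^{2/3})$
batches. An assignment that violates $\Omega(N)$ old constraints violates
$\Omega(N^{2/3})$ batches.

\emph{Degree reduction.} As in~\cite{PY91}, replace each variable by one copy per
occurrence. Join the copies by equality constraints along a constant-degree
multigraph with edge expansion at least $1$. Given values for the copies, assign
to each old variable the most frequent value among its copies. Suppose that this
assignment violates $V$ old constraints and that $V'$ copies disagree with it.
Then the copies violate at least $V'/2$ equalities and at least
$\max\{0,V-V'\}$ other constraints, hence at least $V/2$ in total.

\emph{Comparisons.} Let the alphabet now be $[a]$, and put $q=a^2$. If some
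constraint has no satisfying pair, the formula is unsatisfiable, and we output a
fixed unsatisfiable instance. Otherwise, let every variable take values in $[q]$,
read through a fixed map onto $[a]$. For each constraint, add a variable whose
values are read through a map onto the satisfying pairs. Replace the constraint by
the requirement that this pair agrees with its two variables. These are two
equalities, hence four comparisons.
\end{proof}

\begin{proposition}
\label{prop:csp-to-tree}
Fix $\Delta$. From a comparison instance of degree $\Delta$ one can construct, in
time polynomial in $L$ and $q$, a tree cover instance and a number $N_0\le 8L$
such that:
\begin{enumerate}
\item all demands and sizes are $O(q^2(9L)^{2L})$;
\item if the comparison instance is satisfiable, some cover has $N_0$ segments;
\item if some cover has at most $N_0+g$ segments, where $0\le g<L$, then some
assignment violates at most $2\Delta g$ constraints.
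\end{enumerate}
\end{proposition}

\begin{proof}
Number the two occurrences of variables in constraint $e\in[L]$ by $2e-1$ and
$2e$. With $\pi_{2e-1}=\varphi$ and $\pi_{2e}=q+1-\psi$, the constraint reads
\begin{equation}
\label{eq:comparison}
\pi_{2e-1}(x_u)+\pi_{2e}(x_v)\ge q+1 .
\end{equation}
Put $Q=\Delta q$, $\lambda_w=Q(9L)^{2L-w}$ for $0\le w\le 2L$, and $U=\lambda_0$.
The tree consists of a path ending at the root, called the \emph{handle}, and one
path per variable, called its \emph{bristle}. Each bristle hangs from the lowest
node of the handle. We describe all paths from bottom to top.

\emph{The handle.} For $e=1,\dots,L$, the handle has a \emph{gate} node with
demand $\lambda_{2e-1}+\lambda_{2e}$, followed by the nodes
$(2e-1,1),\dots,(2e-1,q)$ and $(2e,1),\dots,(2e,q)$. Their demands are
\[
h(2e-1,t)=U(q+t)+\lambda_{2e-1},\qquad h(2e,t)=U(2q+1-t)+\lambda_{2e}.
\]
For each $z\in[q]$ there are two segments of size $U(q+z)$. Segment $A_{e,z}$
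starts at $(2e-1,1)$ and ends just below $(2e,q+1-z)$. Segment $B_{e,z}$ starts
just above $(2e-1,z)$ and ends at $(2e,q)$.

\emph{The bristles.} Consider a variable with occurrences $w_1,\dots,w_k$. Its
bristle consists of \emph{entry} stretches $1,\dots,k$, one \emph{closing}
stretch, and \emph{exit} stretches $1,\dots,k$. Every stretch has nodes
$0,\dots,q+1$, numbered downward in the closing stretch and upward in the others.
Node $t$ has demand $i(Q+t)$ in entry stretch $i$, and demand $k(Q+t)$ in the
closing stretch. Every node of exit stretch $i$ has demand
\[
(k-i+1)Q+\lambda_{w_1}+\dots+\lambda_{w_{i-1}} .
\]
For $0\le i\le k$ and $z\in[q]$ there is a segment $F_{i,z}$ of size $Q+z$.
Segment $F_{0,z}$ starts at the bottom of the bristle and ends just below node $z$
of the closing stretch. For $i\ge1$, segment $F_{i,z}$ starts just above node $z$
of entry stretch $i$ and ends just below node $\pi_{w_i}(z)$ of exit stretch $i$.

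\emph{The wires.} For each occurrence $w=w_i$ and each $y\in[q]$ there is a
segment $W_{w,y}$ of size $\lambda_w$, called a \emph{wire} of index $w$. It runs
from node $y$ of exit stretch $i$ to the handle node $(w,y)$.

Constraint $e$ \emph{owns} the segments $A_{e,z}$ and $B_{e,z}$ and the wires of
index $2e-1$ and $2e$. A variable owns its segments $F_{i,z}$. Allot $4$ segments
to each constraint and $k+1$ to each variable with $k$ occurrences. Let $N_0$ be
the total allotment. Then $N_0\le8L$, and the first property is clear.

\emph{From an assignment to a cover.} For a variable with value $x$, take all
$F_{i,x}$, and take $W_{w,\pi_w(x)}$ for each of its occurrences $w$. Node $t$ of
entry stretch $i$ lies in $i$ segments of size $Q+x$ if $t\le x$, and in $i+1$
such segments otherwise. This suffices, since $(i+1)(Q+1)\ge i(Q+q+1)$. The same
holds for the closing stretch, with $i=k$. A node of exit stretch $i$ lies in
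$F_{i+1,x},\dots,F_{k,x}$, in the wires of index $w_1,\dots,w_{i-1}$, and in
either $F_{i,x}$ or the wire of index $w_i$. All sizes are at least $Q$, so its
demand is met.

For constraint $e$, let $z=\pi_{2e-1}(x_u)$ and take $A_{e,z}$ and $B_{e,z}$.
These two segments meet the demands of all nodes $(2e-1,t)$ and $(2e,t)$, except
for $(2e-1,z)$ and $(2e,q+1-z)$. Those two nodes lack $\lambda_{2e-1}$ and
$\lambda_{2e}$, respectively. The two wires of $e$ reach them,
by~\eqref{eq:comparison}, and also meet the demand of the gate.

\emph{From a cover to an assignment.} The cover has fewer than $9L$ segments.
Hence, for every $w\ge0$, its wires of index greater than $w$ have total size less
than $\lambda_w$. In particular, all its wires have total size less than $U$.

Consider constraint $e$. Its gate forces at least two wires of index $2e-1$ or
$2e$. Node $(2e-1,1)$ forces some $A_{e,z}$, and node $(2e,q)$ forces some
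$B_{e,z'}$. Thus $e$ owns at least four segments of the cover. Suppose that it
owns exactly four. Node $(2e-1,z')$ is not in $B_{e,z'}$, so $z\ge z'$. Node
$(2e,q+1-z)$ is not in $A_{e,z}$, so $z'\ge z$. Hence these two nodes need
$\lambda_{2e-1}$ and $\lambda_{2e}$ from wires. The two wires of $e$ are therefore
$W_{2e-1,y}$ and $W_{2e,y'}$ with $y\ge z$ and $y'\ge q+1-z$, and so
\begin{equation}
\label{eq:wires}
y+y'\ge q+1 .
\end{equation}

Next consider a variable, and let $n_i$ be the number of its segments $F_{i,z}$,
$z\in[q]$, in the cover. The bottom node gives $n_0\ge1$. Node $q+1$ of entry
stretch $i$ gives $n_0+\dots+n_i\ge i+1$. Thus the variable owns at least $k+1$
segments of the cover. Call it \emph{good} if neither it nor any of its
constraints exceeds its allotment.

For a good variable, the cover has exactly one wire of each index $w_i$. Since
$(k-i)(Q+q)<(k-i+1)Q$, a node of exit stretch $i$ outside the wire of index $w_i$
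lies in at least $k-i+1$ segments owned by the variable. For node $0$ this gives
$n_i+\dots+n_k\ge k-i+1$. Hence all $n_i$ equal $1$. Let $F_{i,z_i}$ be the
chosen segments. Node $z_i$ of entry stretch $i$ gives
$iz_i\le z_0+\dots+z_{i-1}$, so $z_i\le z_0$ by induction. Node $z_0$ of the
closing stretch gives $kz_0\le z_1+\dots+z_k$. Thus all $z_i$ have a common value
$x$, which we assign to the variable. Node $\pi_{w_i}(x)$ of exit stretch $i$ lies
in only $k-i$ of these segments, so the chosen wire $W_{w_i,y}$ has
$y\le\pi_{w_i}(x)$.

By~\eqref{eq:wires}, every constraint whose variables are good is satisfied. At
most $g$ owners exceed their allotment, so at most $2g$ variables are not good.
These occur in at most $2\Delta g$ constraints.
\end{proof}

\begin{theorem}
\label{thm:hardness}
There is a constant $\varepsilon_0>0$ such that the following hold for late-jobs
instances of GSP.
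\begin{enumerate}[label=(\alph*)]
\item It is NP-hard to approximate $\OPT$ within a factor of $1+\varepsilon_0$.
\item Let $0<\delta\le1/2$. Suppose that a $(1+\varepsilon_0)$-approximation can
be computed in time $2^{O((\log n)^{3/2-\delta})}$ whenever all dates and sizes
are at most $2n$. Then 3-SAT with $m$ clauses can be solved in time
$2^{m^{1-2\delta/3+o(1)}}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:gap}, Proposition~\ref{prop:csp-to-tree}, and
Proposition~\ref{prop:tree-to-gsp} in turn. A satisfiable formula gives
$\OPT\le N_0$. An unsatisfiable formula gives
$\OPT\ge N_0+\xi L/(2\Delta)\ge(1+\xi/(16\Delta))N_0$. Put
$\varepsilon_0=\xi/(32\Delta)$. With option (i) of Lemma~\ref{lem:gap}, the
reduction takes polynomial time. This proves (a).

With option (ii), the number of jobs and the largest number $T_0$ of the instance
are at most $2^{m^{2/3+o(1)}}$. Add $T_0$ unit jobs with release date $T_0$ and
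with due date and hard deadline $2T_0$. The optimum is unchanged, all numbers are
at most $2n$, and $\log n\le m^{2/3+o(1)}$. This proves (b).
\end{proof}

The case $\delta=1/2$ of part (b) is polynomial time. For every $\delta$, the
conclusion contradicts the Satisfiability Hypothesis of Stearns and
Hunt~\cite{SH90}, by which satisfiability of formulas of size $m$ cannot be
decided in time $2^{O(m^{c})}$ for any $c<1$. We do not assume the Exponential
Time Hypothesis.

\section{From general scheduling to covering using rows}
\label{sec:rows}

This section prepares the upper bound. The reduction follows~\cite{BP14,RW21,ARW25},
and we prove it in the form that we need. From now on, $\varepsilon\in(0,1]$ is
such that $1/\varepsilon$ is an integer, and $\OPT$ is finite.

\paragraph{Normalization.}
By Lemma~\ref{lem:horn}, some optimal schedule never idles while a released job is
unfinished. All such schedules have the same busy periods, and each busy period
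is a separate instance. We therefore assume that there is one busy period
$[0,T]$, where $n\le T=\sum_jp_j\le nP$. The case $T=1$ is trivial, so let
$T\ge2$.

Let $c^*$ be the largest cost of a job in such an optimal schedule. We try all of
the at most $nT$ candidates for $c^*$. If $c^*=0$, the latest zero-cost deadlines
in $[0,T]$ are feasible. Otherwise, replace each value $f_j(t)>c^*$ by $\infty$,
and raise each value below $\varepsilon c^*/n$ to $\varepsilon c^*/n$. No schedule
becomes cheaper, and the optimum grows by a factor of at most $1+\varepsilon$.
After scaling, all finite costs lie in $[1,n/\varepsilon]$. Below, $\OPT$ refers
to this normalized instance.

A deadline vector is \emph{admissible} if it is feasible, and $d_j\le T$ and
$f_j(d_j)<\infty$ for all $j$. Let $d^*$ be the admissible vector of completion
times of an optimal schedule.

\paragraph{Columns and demands.}
We call the integers of $[0,T)$ \emph{columns} and identify column $t$ with the
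slot $[t,t+1]$. Put $D(s,t)=\sum_{j:\,s\le r_j\le t}p_j-(t-s)$. Then
\begin{equation}
\label{eq:cover-form}
\sigma_d(s,t)=\sum_j p_j\,\one[s\le r_j\le t<d_j]-D(s,t).
\end{equation}
For $t\ge T$ we have $D(s,t)\le0$, because all jobs can finish by time $T$. So
only the pairs with $0\le s\le t<T$ matter.

\paragraph{Rows and items.}
Let $\Lambda=2^{1/\varepsilon}$, and fix an \emph{offset}
$u\in\{0,\dots,1/\varepsilon-1\}$. The numbers $2^u\Lambda^\ell$ with
$\ell\in\mathbb{Z}$ are called \emph{levels}. For a job $j$ and a level $c$, the
columns $t\ge r_j$ with $c/\Lambda<f_j(t+1)\le c$ form an interval. If this
interval is nonempty, it is a \emph{row} of $j$.

An \emph{item} $i$ is a nonempty subinterval $[\alpha_i,\beta_i)$ of a row. We
write $c_i$ for the level of the row, and $r_i,p_i,f_i,d_i,C_i$ for the
corresponding data of its job. The \emph{class} of $i$ is the pair $(p,c_i)$,
where $p$ is the power of two with $p\le p_i<2p$. The number $\kappa$ of classes
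is $O(\log T\cdot\log(T/\varepsilon))$. A \emph{tiling} is a set of items obtained
by keeping each row whole or breaking it into two intervals.

A solution for a tiling chooses an integral \emph{end} $e_i$ with
$\alpha_i\le e_i\le\beta_i$ for every item. Item $i$ costs $g_i=0$ if
$e_i=\alpha_i$, and $g_i=f_i(e_i)$ otherwise. Thus
\begin{equation}
\label{eq:ratio}
c_i/\Lambda<g_i\le c_i\qquad\text{whenever }e_i>\alpha_i .
\end{equation}
The \emph{coverage} of a set $G$ of items is
\[
\cov_G(s,t)=\sum_{i\in G}p_i\,\one[r_i\ge s,\ \alpha_i\le t<e_i].
\]
We omit $G$ when it is the whole tiling. A deadline vector $d$ \emph{induces} the
ends $e_i=\min\{\beta_i,\max\{\alpha_i,d_i\}\}$. We denote the resulting costs by
$g_i(d)$ and their sum by $g(d)$. They are nondecreasing in $d$. Finally, let
$\omega_j(d)$ be the sum of $f_j(\beta)$ over the rows $[\alpha,\beta)$ of $j$
with $\beta<d_j$.

\begin{lemma}[Covering reduction]
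\label{lem:rows}
For every offset and every tiling, the following hold.
\begin{enumerate}
\item Ends with $\cov(s,t)\ge D(s,t)$ for all $0\le s\le t<T$ yield a schedule of
cost at most $\sum_i g_i$.
\item The ends induced by an admissible vector $d$ satisfy
$\cov(s,t)=D(s,t)+\sigma_d(s,t)$.
\item If $d_j\le T$, the items of job $j$ have total induced cost at most
$6f_j(d_j)$.
\end{enumerate}
Moreover, some offset satisfies $\sum_j\omega_j(d^*)\le2\varepsilon\,\OPT$.
\end{lemma}

\begin{proof}
For the first claim, let $d_j$ be the largest end $e_i>\alpha_i$ among the items
of $j$, or $r_j$ if there is none. The items of a job are disjoint, so $d$ is
feasible by~\eqref{eq:cover-form}. In particular $d_j>r_j$, so $f_j(d_j)$ is the
cost of one of the items of $j$. Take the \EDF{} schedule for $d$.

The second claim follows from~\eqref{eq:cover-form}, because each column of
$[r_j,d_j)$ lies in exactly one item of $j$.

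A row of $j$ with $\beta<d_j$ has a level $c$ with
$f_j(\beta)\le c<f_j(\beta+1)\le f_j(d_j)$. Hence $\omega_j(d)$ is at most the
sum of the levels below $f_j(d_j)$. All powers of two below $f_j(d_j)$ sum to at
most $2f_j(d_j)$. The items of $j$ therefore cost at most
$2(\omega_j(d)+f_j(d_j))\le6f_j(d_j)$. Each power of two is a level for exactly one
of the $1/\varepsilon$ offsets, so the last claim follows by averaging.
\end{proof}

In the analysis, we fix an offset with
$\sum_j\omega_j(d^*)\le2\varepsilon\,\OPT$.

\section{Combinatorial structure of near-optimal schedules}
\label{sec:structure}

The algorithm divides the columns recursively and sends each item to one
subproblem. An item can help to meet demands in other subproblems as well. We
account for this help in aggregate, through blocks. The exceptions are at most two
intervals of columns per item, one at each of its ends, which we call its islands.
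An item whose islands go to different subproblems is broken in two and may be paid
for twice.

We first define these decompositions. We then show that the extra payments can be
kept small, and finally that every block has a short description. The result is
Theorem~\ref{thm:block-island}. We use the parameters
\begin{gather*}
H=\lceil\log_2T\rceil,\qquad
\eta=\frac{\varepsilon}{48\Lambda H},\qquad
K=\frac2\eta+5,\qquad
M_1=\frac{4K^2\kappa}{\eta},\qquad
K'=2K^2\kappa M_1,\\
K''=H(K+K'),\qquad
\mu=\frac{\varepsilon}{36\Lambda HK''},\qquad
M_2=\frac{12H\kappa}{\mu}.
\end{gather*}
The numbers $\kappa$, $1/\eta$, $1/\mu$, $K$, $K'$, $K''$, $M_1$, and $M_2$ are
integers bounded by a polynomial in $\Lambda H$.

\subsection{Structured near-optimal solutions}

\subsubsection{Blocks and islands}

A \emph{node} $v$ has a set of items and a family of disjoint intervals of
columns, called its \emph{pieces}. Let $A_v$ be the union of the pieces. Each item
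$i$ of $v$ has a set $E_i$ of \emph{open} columns, which is the intersection of
$[\alpha_i,\beta_i)$ with a union of pieces. These are the columns at which the
coverage of $i$ has not yet been accounted for. The \emph{root} has the single
piece $[0,T)$. Its items are the rows, and all their columns are open. A node with
$|A_v|=1$ is a \emph{leaf}.

\begin{definition}[Split]
\label{def:split}
A \emph{split} of a node $v$ with $|A_v|\ge2$ consists of the following data.
\begin{enumerate}
\item A partition of $[0,T)$ into at most $K$ intervals, called \emph{zones}. We
order them from left to right and write $[y_a,z_a)$ for zone $a$.

An item $i$ of $v$ is a \emph{link} from zone $a$ to a zone $b>a$ if the columns
$\alpha_i$ and $\beta_i-1$ are open, $r_i$ and $\alpha_i$ lie in $a$, and
$\beta_i-1$ lies in $b$. The links with the same $a$, $b$, and class form a
\emph{bundle}. Each bundle is sorted by nondecreasing $\beta_i$, with ties broken
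by job index.
\item A suffix of each bundle. The links in these suffixes are \emph{committed}.
\item At most $K'$ further cuts. The \emph{new pieces} arise by cutting the pieces
of $v$ at these points and at the endpoints of the zones.
\item A partition of the zones into parts, each containing at most $|A_v|/2$
columns of $A_v$. Each part that meets $A_v$ defines a \emph{child} of $v$, whose
pieces are the new pieces in the zones of that part.
\end{enumerate}
\end{definition}

A split processes each item $i$ of $v$ in three steps.
\begin{enumerate}[label=(U\arabic*)]
\item If $i$ is committed, the new piece containing $\alpha_i$ is \emph{settled}
for $i$, and its columns are removed from $E_i$.
\item For each new piece $x\subseteq[r_i,\beta_i)$ that still meets $E_i$, the item
joins the \emph{block} determined by $x$ and the class of $i$. The columns of $x$
are removed from $E_i$.
\item The new pieces that still meet $E_i$ are the \emph{islands} of $i$. An island
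is not contained in $[r_i,\beta_i)$. It is therefore a \emph{left} island, which
contains $r_i-1$, $r_i$, and $\alpha_i$, or a \emph{right} island, which contains
$\beta_i-1$ and $\beta_i$, or both.

Suppose that $i$ has islands in two different children, and let $\gamma$ be the
first column of the right island. Then $i$ is \emph{broken} at $\gamma$. It is
shortened to $[\alpha_i,\gamma)$ and goes to the child of its left island. A new
item $[\gamma,\beta_i)$ goes to the other child. Each of the two keeps its share of
the open columns. In all other cases, $i$ goes to the child that has its islands,
or to the first child if it has none.
\end{enumerate}
When $i$ is broken, the pieces that were removed from $E_i$ all lie to the left of
$\gamma$. The shortened item keeps all settled pieces and block memberships of
$i$.

A \emph{decomposition} is a tree of nodes, obtained from the root by splitting
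until only leaves remain. Its \emph{final items} are the items of its leaves.

\begin{lemma}
\label{lem:decomp}
Every decomposition has the following properties.
\begin{enumerate}
\item Its depth is at most $H$, and every split has at most $K''$ new pieces. Each
item is in at most $HK''$ blocks. Each column lies in the pieces of at most
$H\kappa$ blocks.
\item Neither part of a broken item is broken again. Hence the final items form a
tiling.
\item Let $t$ be a column of a final item $i$. Among the pieces settled for $i$ and
the pieces of the blocks containing $i$, exactly one contains $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each split at least halves the number of columns, and it increases the number of
pieces by less than $K+K'$. This gives the first claim.

After a break at $\gamma$, no piece contains both $\gamma-1$ and $\gamma$. So the
first part never has a right island. Since $\gamma>r_i$, the second part never has
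a left island. This gives the second claim.

An island has at least two columns, so the items of a leaf have no open columns.
Thus each column of a final item is removed from its open set exactly once, in
step (U1) or (U2).
\end{proof}

A deadline vector $d$ \emph{respects} a split, or a decomposition, if $d_i\ge z$
whenever it settles a piece $[y,z)$ for an item $i$.

\subsubsection{Shifting deadlines}

The next lemma is the main step. Say that a bundle from $a$ to $b$ and a bundle
from $a'$ to $b'$ \emph{cross} if $a<a'<b<b'$ or $a'<a<b'<b$. We postpone a few
jobs in every bundle. When two bundles cross, this leaves enough slack to round
the deadlines of one of them to endpoints of new pieces. Breaking an item whose
deadline has been rounded in this way costs nothing.

\begin{lemma}[Deadline shifting]
\label{lem:shift}
Let $v$ be a node with $|A_v|\ge2$, let $d$ be admissible, and let $Z$ be the sum
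of $g_i(d)$ over the items of $v$. There are a split of $v$ and an admissible
vector $d'$ with the following properties.
\begin{enumerate}
\item The vector $d'$ respects the split.
\item If $d'_j<d_j$, then $d'_j=y$ and $d_j<z$ for some new piece $[y,z)$.
\item Charge $f_j(d'_j)$ to job $j$ if $d'_j>d_j$, or if the split breaks an item
$[\alpha,\beta)$ of $j$ at a point $\gamma$ with $\gamma<d'_j\le\beta$. The total
charge is at most $4\Lambda\eta Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a schedule that meets $d$.

\emph{Zones.} For every item $i$ of $v$, put weight $g_i(d)$ on column $r_i$ and
weight $g_i(d)$ on column $\beta_i-1$. Apply Lemma~\ref{lem:quantile} to these
weights with $M=1/\eta$, and to the indicator function of $A_v$ with $M=2$. The
cuts together define at most $K$ zones. Every zone contains at most $|A_v|/2$
columns of $A_v$, and every zone with at least two columns has weight at most
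$2\eta Z$.

A link contains the last column of the zone of its release date. The items of a
job are disjoint, so each job has at most one link. We may therefore change the
deadlines of different links independently.

\emph{Postponed links and suffixes.} Let $B$ be a bundle of class $(p,c)$ from $a$
to $b$. A link $i\in B$ is \emph{early} if $d_i\le z_a$. It is \emph{exposed} if
$d_i\le\beta_i$ and column $d_i-1$ lies in both $A_v$ and zone $b$. No link is both
early and exposed. Let $N_B$ be the number of exposed links, and put
$k_B=\lfloor\eta N_B\rfloor$.

\emph{Postpone} the last $k_B$ early links of $B$, or all of them if there are
fewer, by setting $d'_i=\beta_i$. Commit the longest suffix of $B$ in which every
early link is postponed. This suffix contains all postponed links. Let $Y_B$ be the
set of uncommitted exposed links, and let $V_B$ be the work that $S$ does on their
jobs within zone $b$.

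Call $B$ \emph{large} if $k_B\ge1$ and $Y_B\ne\emptyset$. A large bundle has an
early link that is not postponed, so exactly $k_B$ of its links are postponed.
Moreover, $k_B\ge\eta N_B/2$ and $V_B\le2pN_B$. Hence the postponed links of a large
bundle $B$ have three properties:
\begin{enumerate}[label=(P\arabic*)]
\item their total size is at least $k_Bp\ge\eta V_B/4$;
\item $S$ processes their jobs entirely within zone $a$;
\item their new deadlines are at least $\beta_i$ for every $i\in Y_B$, and in
particular greater than $y_b$.
\end{enumerate}

\emph{Rounding.} If $k_B=0$, add a cut at the deadline of each link of $Y_B$. There
are fewer than $1/\eta$ such links.

A large bundle $B$ is \emph{roundable} if it crosses a large bundle $B'$ with
$V_{B'}\ge V_B$. For a roundable $B$, give weight $1$ to each column of zone $b$ in
which $S$ works on $Y_B$, and weight $0$ to the others. Add the cuts of
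Lemma~\ref{lem:quantile} for these weights and $M=M_1$. There are at most
$K^2\kappa$ bundles, so we have added at most $K'$ cuts in total. This fixes the new
pieces.

For each roundable $B$ and each $i\in Y_B$, let $[y,z)$ be the new piece containing
column $d_i-1$. If $d_i<z$, set $d'_i=y$. All remaining deadlines are unchanged. The
second property of the lemma holds by construction. The first holds because a
committed link from zone $a$ has $d'_i>z_a$.

\emph{Feasibility.} Fix $s\le t$, and apply~\eqref{eq:free-late} to the vector $d'$
and the schedule $S$. We must show that $\free(s,t)\ge\late(s,t)$, and we may assume
that $\late(s,t)>0$.

A job that contributes to $\late(s,t)$ has $d'_j\le t<d_j$. Thus its link is in
$Y_B$ for a roundable bundle $B$. Its work after time $t$ lies in the new piece
containing $t$, and this piece has at least two columns. By the choice of the cuts,
all of $Y_B$ contributes at most $V_B/M_1$. Let $B$ be a contributing bundle with
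the largest value $V_B$. Then
\[
\late(s,t)\le K^2\kappa\,\frac{V_B}{M_1}=\frac{\eta V_B}{4}.
\]
Let $B$ go from $a$ to $b$, and let $i\in Y_B$ contribute. Then
\[
s\le r_i<z_a\qquad\text{and}\qquad y_b\le t<\beta_i\le z_b .
\]
In particular, every zone strictly between $a$ and $b$ lies within $[s,t]$. Let
$B'$ be a large bundle from $a'$ to $b'$ that crosses $B$ and has $V_{B'}\ge V_B$.
There are three cases.
\begin{itemize}
\item Suppose that $a<a'<b<b'$. By (P2), the postponed jobs of $B'$ run within
$[s,t]$. By (P3), their new deadlines exceed $y_{b'}\ge z_b>t$. By (P1),
$\free(s,t)\ge\eta V_{B'}/4\ge\eta V_B/4$.
\item Suppose that $a'<a<b'<b$ and $s\le y_a$. By (P2), the postponed jobs of $B$
run within $[s,t]$. By (P3), their new deadlines are at least $\beta_i>t$. By (P1),
$\free(s,t)\ge\eta V_B/4$.
\item Suppose that $a'<a<b'<b$ and $s>y_a$. The jobs of $Y_{B'}$ are released before
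$s$, and zone $b'$ lies within $[s,t]$. Hence $\free(s,t)\ge V_{B'}\ge V_B$.
\end{itemize}
Thus $d'$ is feasible. A deadline is only ever raised to the right endpoint of an
item, so $d'$ is admissible.

\emph{Children.} Form a graph on the zones, with an edge $ab$ for every large bundle
from $a$ to $b$ that is not roundable. Of two crossing large bundles, at least one
is roundable. So no two edges cross when the zones are placed in order on a circle.
The graph is therefore outerplanar and has treewidth at most two. In a
vertex-weighted graph of treewidth at most two, one can delete at most three vertices
so that every remaining component has at most half of the total
weight~\cite[Chapter~7]{Cygan15}. Apply this with each zone weighted by its number of
columns of $A_v$. Each component forms one part, and each deleted zone forms a part
of its own. This completes the split.

\emph{Charges.} By~\eqref{eq:ratio}, an exposed link of class $(p,c)$ has
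$g_i(d)>c/\Lambda$, while a postponed link of this class is charged at most $c$. Since
$k_B\le\eta N_B$, the postponed links are charged at most $\Lambda\eta Z$ in total.

Now let $i$ be broken at $\gamma$, with $\gamma<d'_i\le\beta_i$. Its two islands lie in
zones $a<b$ of different parts, so $i$ is a link of some bundle $B$ from $a$ to $b$. It
has a left island, so it is neither committed nor postponed. Its right island contains
the columns $d'_i-1$ and $d'_i$, so $d'_i$ is not an endpoint of a new piece. It follows
that $d'_i=d_i$, that $i\in Y_B$, that $k_B\ge1$, and that $B$ is not roundable. Thus
$ab$ is an edge, and one of $a$ and $b$ is a deleted zone. This zone contains an
island, so it has at least two columns and weight at most $2\eta Z$. Item $i$
contributes $g_i(d)=f_i(d'_i)$ to that weight. The charges of this kind therefore sum to
at most $6\eta Z$. Finally, $\Lambda+6\le4\Lambda$.
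\end{proof}

\begin{proposition}
\label{prop:cheap}
There are a decomposition and an admissible vector $d$ that respects it such that the
final items have cost $g(d)\le(1+10\varepsilon)\OPT$.
\end{proposition}

\begin{proof}
Start with the root and $d=d^*$. While some node is neither split nor a leaf, apply
Lemma~\ref{lem:shift} to it and replace $d$ by $d'$.

At every moment, the pieces of the unsplit nodes partition $[0,T)$, and this partition
only becomes finer. By the second property of Lemma~\ref{lem:shift}, a deadline that is
at least some endpoint of a piece remains at least that endpoint. Hence the final vector
respects the decomposition.

Let $\Xi$ be the sum of all charges, and let $\hat d_j$ be the largest value that $d_j$
ever takes. Either $\hat d_j=d^*_j$, or $f_j(\hat d_j)$ was charged to $j$. Thus
$\sum_jf_j(\hat d_j)\le\OPT+\Xi$. The items of the nodes of one depth are part of a
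tiling. By Lemma~\ref{lem:rows}, the values $Z$ of these nodes sum to at most
$6(\OPT+\Xi)$. Splits occur at no more than $H$ depths, so
\[
\Xi\le24\Lambda\eta H(\OPT+\Xi)=\frac{\varepsilon}{2}(\OPT+\Xi),
\]
and hence $\Xi\le\varepsilon\,\OPT$.

We bound the final cost job by job. After the last charge to a job, its deadline does
not increase. By Lemma~\ref{lem:rows}, its final items cost at most six times that
charge.

If job $j$ is never charged, its deadline never increases. Its rows $[\alpha,\beta)$ with
$\beta<d^*_j$ give items of total cost at most $2\omega_j(d^*)$. Its rows with
$\alpha\ge d^*_j$ cost nothing. One row remains, and it has $\alpha<d^*_j\le\beta$. If
this row was broken at $\gamma$, then $d_j\le\gamma$ from that step on, because $j$ was not
charged. So its second part costs nothing, and the row contributes at most $f_j(d^*_j)$.
Altogether,
\[
g(d)\le\OPT+2\sum_j\omega_j(d^*)+6\Xi\le(1+10\varepsilon)\OPT.\qedhere
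\]
\end{proof}

\subsubsection{Summaries of blocks}

Fix a decomposition, and let $G$ be a block with piece $x=[y,z)$ and class $(p,c)$. We
regard $G$ as a set of final items. Each $i\in G$ satisfies $r_i\le y$ and
$\alpha_i<z\le\beta_i$. In particular, the items of $G$ belong to different jobs, and
$f_i(z)\le c$.

\begin{definition}[Summary]
\label{def:summary}
A \emph{summary} of $G$ consists of
\begin{itemize}
\item at most three closed time intervals with integral endpoints in $[0,T]$, called
\emph{windows};
\item a partition of $[0,T)$ into at most $2M_2+1$ intervals $R$, and a partition of $x$
into at most $4M_2+1$ intervals $X$;
\item an integer $w(R,X)\in\{0,\dots,T\}$ for every \emph{cell} $R\times X$.
\end{itemize}
A pair $(s,t)$ with $0\le s\le t$ and $t\in x$ is \emph{loose} if $[s,t]$ contains a
window. The ends $e_i$ \emph{satisfy} the summary if the following conditions hold.
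\begin{enumerate}[label=(S\arabic*)]
\item If $i\in G$, $t\in x$, $t\ge\alpha_i$, and $(r_i,t)$ is not loose, then $e_i>t$.
\item For every cell $R\times X$,
\[
\sum_{i\in G}p_i\,\one[r_i\ge\max R,\ \alpha_i\le\min X,\ e_i>\max X]\ge w(R,X).
\]
\end{enumerate}
The \emph{guarantee} of the summary is
\[
\phi_G(s,t)=
\begin{cases}
w(R,X)&\text{if $(s,t)$ is loose and lies in $R\times X$},\\
\sum_{i\in G}p_i\,\one[r_i\ge s,\ \alpha_i\le t]&\text{if $(s,t)$ is not loose}.
\end{cases}
\]
\end{definition}

If the ends satisfy the summary, then
\begin{equation}
\label{eq:guarantee}
\cov_G(s,t)\ge\phi_G(s,t),\qquad\text{with equality if $(s,t)$ is not loose}.
\end{equation}
For a loose pair, this follows from (S2). If $(s,t)$ is not loose and $s\le r_i\le t$,
then $(r_i,t)$ is not loose either, and (S1) applies.

\begin{lemma}[Block summaries]
\label{lem:summary}
Let $d$ be admissible. There are an admissible vector $d'\ge d$ with
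$g(d')\le(1+\varepsilon)g(d)$ and a summary of every block such that the ends induced by
$d'$ satisfy all summaries. Moreover, these ends satisfy
\begin{equation}
\label{eq:error}
\cov_G(s,t)-\phi_G(s,t)\le\frac{\sigma_{d'}(s,t)}{H\kappa}
\end{equation}
for every block $G$, every column $t$ of its piece, and every $s\le t$.
\end{lemma}

\begin{proof}
Let $S$ be the \EDF{} schedule for $d$, with completion times $C_j$.

\emph{Three lists.} Let $G$ be a block with piece $[y,z)$ and class $(p,c)$. Divide the
items $i\in G$ with $C_i<z$ into three lists:
\begin{enumerate}
\item those with $C_i\le y$, in order of nonincreasing release date;
\item those with $C_i>y$ whose job starts at or after $y$, in order of completion;
\item those with $C_i>y$ whose job starts before $y$, in order of completion.
\end{enumerate}
Put $I_i=[r_i,\max\{y,C_i\}]$. We claim that if $h$ precedes $i$ in a list, then $S$
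processes the job of $h$ entirely within $I_i$.

For the first two lists, this follows from the ordering and from $r_i\le y$. In the third
list, $i$ is released and unfinished during the last slot of $h$. So \EDF{} ranks $h$
before $i$. On the other hand, $i$ runs in some slot before time $y$, when $h$ is
unfinished. Hence $h$ was not yet released in that slot. Thus $r_h>r_i$ and $C_h<C_i$,
which proves the claim.

\emph{Raising deadlines.} Suppose that we are given an integer $k_G\ge0$ for each block.
\emph{Choose} the first $k_G$ items of each list of $G$, or the whole list if it is
shorter. Raise the deadline of each chosen item to $z$ if it is smaller. Doing this for
all blocks gives an admissible vector $d'\ge d$. Let $N_G$ be the number of items $i\in G$
with $d'_i>\alpha_i$.

Each $N_G$ is at most $n$ and is nondecreasing in all the integers $k_{G'}$. Start with all
$k_G=0$. While some block has $k_G<\lfloor\mu N_G\rfloor$, increase its $k_G$ by one. This
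process stops, and at the end $k_G=\lfloor\mu N_G\rfloor$ for every block. We use these
values.

If $G$ determines the raised deadline of a job, then the items of that job cost at most
$6c$, by Lemma~\ref{lem:rows}. So $G$ is responsible for an increase of at most $18k_Gc$.
By~\eqref{eq:ratio}, $k_Gc\le\mu\Lambda\sum_{i\in G}g_i(d')$. Each item is in at most $HK''$
blocks, so
\[
g(d')\le g(d)+18\mu\Lambda HK''g(d')=g(d)+\frac{\varepsilon}{2}\,g(d').
\]
Hence $g(d')\le(1+\varepsilon)g(d)$. From now on, $e_i$ denotes the end induced by $d'$.

\emph{Windows.} For each list of $G$ that has an unchosen item, define a window as the
intersection of the intervals $I_i$ over its unchosen items. All these intervals contain
$y$, so the window is nonempty.

To check (S1), let $i\in G$ and $t\in[y,z)$ satisfy $\alpha_i\le e_i\le t$. Since
$t<\beta_i$, we have $C_i\le d'_i\le t<z$. Thus $i$ is an unchosen member of a list, and
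$[r_i,t]$ contains $I_i$. So $(r_i,t)$ is loose.

A list that defines a window has exactly $k_G$ chosen items. By the claim, $S$ processes
their jobs within the window. Their deadlines in $d'$ are at least $z$. Since $S$ meets
$d'$, identity~\eqref{eq:free-late} gives
\begin{equation}
\label{eq:loose-slack}
\sigma_{d'}(s,t)\ge k_G\,p\qquad\text{for every loose pair }(s,t).
\end{equation}

\emph{Cells.} Consider the $N_G$ items of $G$ with $e_i>\alpha_i$. Apply
Lemma~\ref{lem:quantile} with $M=M_2$ three times: on $[0,T)$, counting their release
dates; on $[y,z)$, counting their values $\alpha_i$; and on $[y,z)$, counting their ends
$e_i$. The first application defines the intervals $R$, and the other two together define
the intervals $X$. Let $w(R,X)$ be the left-hand side of (S2). It is at most $T$, and (S2)
holds.

If $(s,t)$ is not loose, then \eqref{eq:error} follows from~\eqref{eq:guarantee}. Let
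$(s,t)\in R\times X$ be loose. An item that is counted in $\cov_G(s,t)$ but not in $w(R,X)$
satisfies
\[
s\le r_i<\max R,\qquad\text{or}\qquad \min X<\alpha_i\le t,\qquad\text{or}\qquad t<e_i\le\max X .
\]
In each case the value lies in an interval that is not a singleton, so each case applies to
at most $N_G/M_2$ items. If $k_G=0$, then $N_G<1/\mu\le M_2$, and there is no such item.
Otherwise $N_G\le2k_G/\mu$, and these items have total size at most
\[
3\cdot\frac{N_G}{M_2}\cdot2p\le\frac{12k_Gp}{\mu M_2}=\frac{k_Gp}{H\kappa}.
\]
Together with~\eqref{eq:loose-slack}, this proves~\eqref{eq:error}.
\end{proof}

\subsubsection{Block--island decomposition}

Given a decomposition, let $\phi_0(s,t)$ be the total size of the final items $i$ such that
$r_i\ge s$, $\alpha_i\le t$, and $t$ lies in a piece settled for $i$. A \emph{certificate}
is a decomposition together with a summary of each block such that
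\begin{equation}
\label{eq:certificate}
\phi_0(s,t)+\sum_{G}\phi_G(s,t)\ge D(s,t)\qquad\text{for all }0\le s\le t<T,
\end{equation}
where the sum ranges over the blocks whose piece contains $t$. This condition does not
involve the ends of the items. Ends are \emph{compatible} with the certificate if they
satisfy all summaries and if $e_i\ge z$ whenever a piece $[y,z)$ is settled for $i$.

\begin{theorem}[Block--island decomposition]
\label{thm:block-island}
\leavevmode
\begin{enumerate}
\item For every offset and every certificate, compatible ends yield a schedule of cost at
most $\sum_ig_i$.
\item For some offset, there is a certificate with compatible ends of total cost at most
$(1+21\varepsilon)\OPT$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $e_i\ge z$ whenever $[y,z)$ is settled for $i$. By the third part of
Lemma~\ref{lem:decomp},
\begin{equation}
\label{eq:cov-sum}
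\cov(s,t)=\phi_0(s,t)+\sum_G\cov_G(s,t),
\end{equation}
where the sum is as in~\eqref{eq:certificate}. For compatible ends, \eqref{eq:guarantee}
and~\eqref{eq:certificate} now give $\cov(s,t)\ge D(s,t)$. The first claim follows from
Lemma~\ref{lem:rows}.

For the second claim, take the decomposition and the vector $d$ of
Proposition~\ref{prop:cheap}, and apply Lemma~\ref{lem:summary}. Since $d'\ge d$, the vector
$d'$ still respects the decomposition. Its induced ends therefore
satisfy~\eqref{eq:cov-sum}. They also satisfy all summaries, and they cost at most
$(1+\varepsilon)(1+10\varepsilon)\OPT\le(1+21\varepsilon)\OPT$. The sum
in~\eqref{eq:cov-sum} has at most $H\kappa$ terms. By~\eqref{eq:error} and
Lemma~\ref{lem:rows},
\[
\phi_0(s,t)+\sum_G\phi_G(s,t)\ge\cov(s,t)-\sigma_{d'}(s,t)=D(s,t).
\]
Hence the decomposition and the summaries form a certificate.
\end{proof}

\subsection{Algorithmic consequences}

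The deadline shifts above serve only to prove that a good certificate exists. The algorithm
searches all certificates, one node at a time.

\subsubsection{A quasi-polynomial-time approximation scheme}

A \emph{quota} is a constraint of the form $\sum_{i\in F}p_i\,\one[e_i>t]\ge w$, where $F$ is
a set of items, $t$ is a column, and $w\in\{0,\dots,T\}$. Each condition (S2) is a quota.
The conditions (S1) and the settled pieces give lower bounds on single ends.

A call of Algorithm~\ref{alg:solve} receives a node $v$, a lower bound $\ell_i$ on the end
of each of its items, a list of quotas on these items, and residual demands $D_v(s,t)$ for
$t\in A_v$ and $0\le s\le t$. At the root, $\ell_i=\alpha_i$, there are no quotas, and the
residual demands are $D$. When an item is broken at $\gamma$, its lower bound and its quotas
concern only columns to the left of $\gamma$. They stay with the shortened item, and the new
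item has lower bound $\gamma$.

\begin{algorithm}[htbp]
\caption{\textsc{Solve}$(v,\ \ell,\ \text{quotas},\ D_v)$}
\label{alg:solve}
\DontPrintSemicolon
\If{$v$ is a leaf}{
  \lIf{some residual demand is positive}{\Return $\infty$}
  \Return the least cost of ends with $\ell_i\le e_i\le\beta_i$ that meet all quotas, or $\infty$ if there are none\;
}
$\mathit{best}\leftarrow\infty$\;
\ForEach{split of $v$ and choice of summaries for the blocks it creates}{
  Subtract from $D_v$ the guarantees of the new blocks and the contributions to $\phi_0$ of the newly settled pieces\;
  Raise the bounds $\ell_i$ as required by the settled pieces and by (S1)\;
  Add the quotas (S2) to the list\;
  \ForEach{way of writing the value $w$ of each quota as a sum of nonnegative integers, one per child}{
    Give each child every quota, restricted to its items and with its share of $w$\;
    $\mathit{best}\leftarrow\min\{\mathit{best},\ \text{sum of the values of \textsc{Solve} on the children}\}$\;
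  }
  Undo the changes to $D_v$, $\ell$, and the list of quotas\;
}
\Return $\mathit{best}$\;
\end{algorithm}

\begin{theorem}
\label{thm:qptas}
For every $\varepsilon\in(0,1]$, GSP has a deterministic $(1+\varepsilon)$-approximation
algorithm with running time
\[
2^{(2^{1/\varepsilon}\log(nP))^{O(1)}}.
\]
\end{theorem}

\begin{proof}
For every candidate $c^*$ and every offset, run Algorithm~\ref{alg:solve} at the root and
store the minimizing choices. Convert each finite result into a schedule as in
Lemma~\ref{lem:rows}. Return the schedule that is cheapest under the original costs.

We claim that the value at the root is the least cost of compatible ends, taken over all
certificates. A choice of splits and summaries throughout the recursion is exactly a
decomposition with summaries. All terms of~\eqref{eq:certificate} for a column $t$ are
created on the path from the root to the leaf of $t$. The tests of the residual demands at
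the leaves therefore check precisely~\eqref{eq:certificate}. The items of a quota are
partitioned among the children, and its left-hand side is a sum of nonnegative integers. So
a quota holds if and only if its value can be divided into shares that the children meet.
Once the shares are fixed, the children have disjoint items and columns and can be optimized
separately. This proves the claim.

By Theorem~\ref{thm:block-island} and the normalization, the returned schedule has
approximation ratio at most $(1+\varepsilon)(1+21\varepsilon)\le1+43\varepsilon$.

We now bound the running time. A split creates at most $K''\kappa$ blocks. Hence every call
has at most
\[
HK''\kappa(2M_2+1)(4M_2+1)=(\Lambda H)^{O(1)}
\]
quotas. At a leaf, process the items one at a time by dynamic programming. The state records
the amount collected for each quota, capped at $T$. There are $(T+1)^{(\Lambda H)^{O(1)}}$
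states, and each item has at most $T+1$ possible ends.

At any other node, a split is given by its zones, the length of one suffix per bundle, its
cuts, and its partition of the zones. Together with the summaries and the shares, this is a
list of $(\Lambda H)^{O(1)}$ integers in $\{0,\dots,T\}$. Each such list causes at most $K$
recursive calls and a further amount of work that is polynomial in $T$ and $\Lambda$. The
recursion has depth at most $H$, and $T\le2^H$. The total time is therefore
$2^{(\Lambda H)^{O(1)}}$. Recall that $\Lambda=2^{1/\varepsilon}$ and $T\le nP$. Running the
algorithm with $1/\lceil43/\varepsilon\rceil$ in place of $\varepsilon$ proves the theorem.
\end{proof}

\subsubsection{Consequence for top-\texorpdfstring{$k$}{k} objectives}

The shifted formulation used in~\cite{AS26} for $k$-sum lateness stays within GSP when it is
applied to arbitrary costs. This gives a scheme for the sum of the $k$ largest costs, for
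instance the $k$ largest weighted tardiness values of jobs with release dates.

\begin{corollary}
\label{cor:topk}
Let $k\in[n]$ be part of the input. The sum of the $k$ largest values $f_j(C_j)$ can be
minimized within a factor of $1+\varepsilon$ in the time stated in Theorem~\ref{thm:qptas}.
\end{corollary}

\begin{proof}
For every $\theta\ge0$ and every schedule, the objective is at most
\[
k\theta+\sum_j\max\{0,f_j(C_j)-\theta\},
\]
with equality when $\theta$ is the $k$-th largest cost. For fixed $\theta$, minimizing the
sum is an instance of GSP. Some optimal schedule has $r_j<C_j\le r_j+nP$ for all $j$, so
there are at most $n^2P$ candidates for its $k$-th largest cost. Apply
Theorem~\ref{thm:qptas} for each candidate and keep the best schedule. For the correct
candidate, the displayed expression is at most $1+\varepsilon$ times the optimum, because
$k\theta\ge0$.
\end{proof}

\section{Conclusions and open problems}

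The general scheduling problem has a QPTAS when processing times are quasi-polynomially
bounded, and it is APX-hard when they are not bounded. Under the Satisfiability Hypothesis,
the QPTAS cannot be improved to a PTAS even when all numbers are linear in $n$.

Three quantitative questions are not settled here. The exponent of $\log(nP)$ in
Theorem~\ref{thm:qptas} is a large constant, while Theorem~\ref{thm:hardness} only excludes
exponents below $3/2$. The factor $2^{1/\varepsilon}$ comes from the ratio of costs within a
row, and we do not know whether it can be replaced by a polynomial in $1/\varepsilon$.
Finally, the constant $\varepsilon_0$ is small, and our results do not determine the best
ratio attainable in polynomial time.

\end{document}
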